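\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\SN}{\mathbb{S}_N}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\td}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Spin Distributions for Spherical Spin Glasses without Genericity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the limiting spin distribution of the spherical mixed $p$-spin model for every mixture with $\xi''(1)<\infty$, at every temperature and external field, with no genericity or parity assumption and no perturbation. The spins form a Gaussian process on the Ruelle cascade of the Parisi measure. The main step is to show that violations of ultrametricity are exponentially unlikely in every model except the pure $2$-spin model at zero field, where this is known to fail.
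\end{abstract}
\maketitle

\section{Introduction}

At low temperature, a mean field spin glass is expected to split into pure states arranged on a tree, whose geometry and weights are governed by one probability measure on $[0,1]$ \cite{MPV}. For spherical spins, the corresponding formula for the free energy is due to Crisanti and Sommers \cite{CS} and was proved by Talagrand \cite{Tal} and Chen \cite{Chen}. Panchenko \cite{PanUltra} showed that the tree structure follows from the Ghirlanda--Guerra identities \cite{GG}.

The free energy yields these identities only for the powers of the overlap that occur in the Hamiltonian. Descriptions of the Gibbs measure therefore usually assume that the model is \emph{generic}, meaning that these powers and the constants span a dense subspace of $C[-1,1]$. This applies in particular to spin distributions, the joint laws of finitely many coordinates of finitely many replicas. Building on \cite{PanSpin}, Auffinger and Jagannath \cite{AJ} represented them by a branching diffusion for generic models on the hypercube. Adhikari \cite{Adh} gave such a representation on the sphere, for generic mixtures with $\beta_p\le p^{-2}$ and no field. A model with finitely many interactions is never generic.

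Less is known about other spherical models. Panchenko and Talagrand \cite{PT} treated the pure $2$-spin model and found the possible values of the overlap in pure models of even degree. The Gibbs measure at sufficiently low temperature was described by Subag \cite{SubGibbs} for pure models, and by Ben Arous, Subag and Zeitouni \cite{BSZ} for mixtures close to pure. On the hypercube, Aronow and Lopatto \cite{AL} recently removed genericity for all even mixtures with exponentially decaying coefficients, through the cavity field of a single Ising spin. Here we remove it on the sphere by a different method, which allows odd interactions and gives exponential bounds.

For $x,y\in\mathbb{R}^N$ write $x\cdot y=N^{-1}\sum_i x_iy_i$ and $|x|^2=x\cdot x$, and let $\SN=\{|x|=1\}$. Integrals over spheres are taken with respect to the uniform probability measure. With i.i.d.\ standard Gaussian couplings $g$, set
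\[
H_p(\sigma)=\frac{\beta_p}{N^{(p-1)/2}}\sum_{i_1,\dots,i_p}g_{i_1\dots i_p}\sigma_{i_1}\cdots\sigma_{i_p},\qquad
H(\sigma)=h\sum_i\sigma_i+\sum_{p\ge2}H_p(\sigma),
\]
where $h,\beta_p\ge0$. Put $\beta_1=h$, $\xi_p(t)=\beta_p^2t^p$ and $\xi=\sum_{p\ge1}\xi_p$. Let $G(\mathrm{d}\sigma)=Z^{-1}e^{H(\sigma)}\mathrm{d}\sigma$ be the Gibbs measure on $\SN$. The replicas $\sigma^1,\sigma^2,\dots$ have law $\nu=\E G^{\otimes\infty}$ and overlaps $R_{ll'}=\sigma^l\cdot\sigma^{l'}$. We make only the following assumption, which holds whenever $\beta_p=O(p^{-2})$.

\begin{ass}\label{ass}
$\xi''(1)<\infty$.
\end{ass}

We call the model \emph{even} if $\xi$ is an even function, and \emph{exceptional} if $\xi(t)=\beta_2^2t^2$.

\subsection{Main Results}

For a probability measure $\zeta$ on $[0,\hat q]$ with $\hat q<1$, let $\alpha(t)=\zeta([0,t])$ and $\psi(t)=\int_t^1\alpha$. The Crisanti--Sommers formula states that $N^{-1}\E\log Z$ converges to
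\begin{equation}\label{eq:CS}
\cP=\min_\zeta\frac12\Big(\xi'(0)\psi(0)+\int_0^1\xi''\psi+\int_0^{\hat q}\frac1\psi+\log(1-\hat q)\Big).
\end{equation}
From now on $\zeta$ is the unique minimizer, the Parisi measure, and $q_*=\max\supp\zeta$. It is characterized by the condition $\supp\zeta\subset S$ \cite[Proposition 2.1]{Tal}, where
\begin{equation}\label{eq:S}
F(t)=\xi'(t)-\int_0^t\psi^{-2},\qquad f(t)=\int_0^tF,\qquad S=\{t\in[0,1):f(t)=\max f\}.
\end{equation}

A symmetric array $Q$ with unit diagonal is \emph{ultrametric} if $Q_{ab}\ge\min(Q_{ac},Q_{bc})$ for all $a,b,c$. The overlap array of the Ruelle cascade of $\zeta$ is the unique exchangeable ultrametric array with values in $[0,1]$ such that, for all $n\ge1$,
\begin{equation}\label{eq:GG}
\mathrm{Law}\big(Q_{1,n+1}\,\big|\,(Q_{ab})_{a,b\le n}\big)=\frac1n\Big(\zeta+\sum_{a=2}^n\delta_{Q_{1a}}\Big);
\end{equation}
see \cite[Chapter 2]{PanBook}. Let $M=h\psi(0)$.

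\begin{thm}\label{thm:main}
Suppose that Assumption \ref{ass} holds, and let $Q$ be the overlap array of the Ruelle cascade of $\zeta$. Given $Q$, let $(W_i^l)_{l\ge1}$, for $i\ge1$, be i.i.d.\ centered Gaussian sequences with covariance $Q_{ll'}-M^2$. Let $\epsilon_l$ be independent uniform signs if the model is even, and $\epsilon_l=1$ otherwise. Then under $\nu$, in the sense of finite dimensional distributions,
\[
\big((R_{ll'}),(\sigma_i^l)\big)\longrightarrow\big((\epsilon_l\epsilon_{l'}Q_{ll'}),(\epsilon_l(M+W_i^l))\big).
\]
\end{thm}

In particular, the law of $|R_{12}|$ converges to the Parisi measure, and the limit of $(|R_{ll'}|)$ satisfies all the Ghirlanda--Guerra identities. This covers, for instance, pure models of odd degree at all temperatures and polynomial mixtures with full replica symmetry breaking. In Section \ref{sec:local} we recover the representation of \cite{Adh}.

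Let $\cU_n$ be the set of $n\times n$ matrices $(\epsilon_a\epsilon_bQ_{ab})$, where $Q$ is ultrametric with off-diagonal entries in $S$, and the signs $\epsilon_a$ are arbitrary if the model is even and equal to $1$ otherwise. Write $R^n=(R_{ab})_{a,b\le n}$.

\begin{thm}\label{thm:ultra}
Suppose that Assumption \ref{ass} holds and the model is not exceptional. For every $n\ge2$ and $\eta>0$ there is $c>0$ such that, for large $N$,
\[
\nu\big(\mathrm{dist}(R^n,\cU_n)\ge\eta\big)\le e^{-cN}.
\]
Conversely, $R^n$ lies in any given neighborhood of a point of $\cU_n$ with probability $e^{-o(N)}$.
\end{thm}

The new part is the upper bound. The converse is due to Huang and Sellke \cite{HS} when $\sum2^p\beta_p^2<\infty$. Panchenko and Talagrand \cite[Theorem 2]{PT} showed that the upper bound fails for the exceptional model at low temperature, and they raised the possibility that it fails for other models too. By Theorem \ref{thm:ultra}, on the sphere there is no other such model.

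We now outline the proof. Given any number of replicas, the law of the disorder is more log-concave than a standard Gaussian. For one replica, this fact was used with the Brascamp--Lieb inequality in recent work on non-convex models \cite{BM,Ho,CHI}. We use it twice in Section \ref{sec:comp}. Concentration shows that every replica has ancestors at all levels of $S$. Harg\'e's convex comparison inequality \cite{Harge} then bounds the free energy of a further replica, at a prescribed position relative to these ancestors, by the free energy of one ordinary spherical model. No interpolation for coupled systems is needed, which is why odd interactions cause no difficulty. The role of the ancestors comes from Subag's work \cite{SubLand}. Our inequality is a one-sided counterpart of the Gaussian conditioning of Dembo and Subag \cite{DS}, who treat generic models with finite replica symmetry breaking.

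In Section \ref{sec:ultra} we show that the bound is strictly below the full free energy unless the position is ultrametric. The computation on a gap of $S$ extends the one-step band estimates of \cite{HS}. In Section \ref{sec:spin}, integration by parts at the ancestors gives \eqref{eq:GG}, and rotation invariance gives the law of the spins.

\section{The Comparison Inequality for the Sphere}\label{sec:comp}

In Sections \ref{sec:comp} and \ref{sec:ultra} the model is not exceptional, and the field is replaced by $H_1(\sigma)=h\sum_ig_i\sigma_i$. Then $H$ is centered, has covariance $N\xi(x\cdot y)$ on the unit ball, and is invariant in law under rotations. We return to the deterministic field in Section \ref{sec:proofultra}.

\subsection{Bounds from the variational formula}

The following facts are proved in Appendix \ref{app}.

\begin{lm}\label{lm:S}
\begin{enumerate}
\item[(i)] $S$ is a finite union of closed intervals, which may be points. We have $F=0$ on $S$, and $\xi''\psi^2=1$ on each nondegenerate interval of $S$.
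\item[(ii)] $q_0:=\min S$ equals $\min\supp\zeta$. It is positive if and only if $h>0$, and it is then the only solution of $\xi'(t)=t/\psi(0)^2$ in $[-q_0,q_0]$.
\item[(iii)] If $S\ne\{q_0\}$, then $\xi''$ is strictly increasing on $[0,1]$. If $S$ contains a nondegenerate interval, then $\xi''$ is not a monomial.
\end{enumerate}
\end{lm}

Define
\[
\cE(t)=\frac12\Big(\xi'(0)\psi(0)+\int_0^t\big(\xi''\psi+1/\psi\big)\Big).
\]
Let $Y$ be a centered Gaussian process with covariance $N\kappa(u\cdot u')$, where $\kappa$ is a power series with nonnegative coefficients and $\kappa(0)=0$. Taking $\psi$ as a trial function in the ground state formula \eqref{eq:GS} gives, for $0<t<1$,
\begin{equation}\label{eq:GB}
\lim\frac1N\E\max_{|u|^2=t}Y(u)\le\frac12\Big(\kappa'(0)\psi(0)+\int_0^t\big(\kappa''\psi+1/\psi\big)\Big).
\end{equation}
For $0\le z\le q<1$, taking $\psi(\cdot\vee q)$ on $[z,1]$, rescaled to $[0,1]$, as a trial function in \eqref{eq:CS} gives
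\begin{equation}\label{eq:PB}
\lim\frac1N\E\log\int_{|u|^2=1-z}e^{Y(u)}\td u+\frac12\log(1-z)\le\cB(\kappa,z,q).
\end{equation}
Here, with $L=\psi(q)$ and any $\hat q\in(q\vee q_*,1)$,
\[
2\cB(\kappa,z,q)=\kappa'(0)L+\int_z^1\kappa''(\tau-z)\psi(\tau\vee q)\td\tau+\frac{q-z}L+\int_q^{\hat q}\frac1\psi+\log(1-\hat q).
\]
When $\kappa''=\xi''(z+\cdot)$, this becomes
\begin{equation}\label{eq:B}
\cB(\kappa,z,q)=\cP-\cE(q)+\frac L2\big(\kappa'(0)+\xi'(q)-\xi'(z)\big)+\frac{q-z}{2L}.
\end{equation}

\subsection{Construction of attained configurations}

We identify $H_p$ with the associated symmetric $p$-linear form. Its norm equals $\|H_p\|=\max_{\SN}|H_p|$ by Banach's theorem, so $H_p$ is $p\|H_p\|$-Lipschitz on the unit ball. A union bound over a $1/(2p)$-net shows that the event
\[
\Omega=\{\|H_p\|\le Nb_p\text{ for all }p\},\qquad b_p=6\beta_p\sqrt{\log5p},
\]
has probability at least $1-e^{-N}$. By Assumption \ref{ass}, $\sum b_p<\infty$. Hence on $\Omega$ the function $H/N$ is bounded and uniformly continuous on the unit ball, and its derivatives are bounded on smaller balls, all uniformly in $N$.

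Fix a free ultrafilter on $\mathbb{N}$, and call a sequence of events \emph{negligible} if $N^{-1}$ times the logarithm of their probability has a negative limit along it. A finite union of negligible events is negligible. An event that is negligible for every ultrafilter has exponentially small probability.

\begin{defn}
A \emph{configuration} is a family $(x^a)_{a\in I}$ of unit vectors spanning a Hilbert space, together with symmetric $p$-linear forms $\sH_p$ on that space of norm at most $b_p$. Its \emph{coordinates} are the numbers $x^a\cdot x^b$ and $\sH_p(x^{a_1},\dots,x^{a_p})$. It is \emph{attained} if, for every finite list of coordinates and every $\eta>0$, the event that the quantities $\sigma^a\cdot\sigma^b$ and $H_p(\sigma^{a_1},\dots,\sigma^{a_p})/N$ are within $\eta$ of these coordinates is not negligible under $\nu$.
\end{defn}

We write $\sH_p(x)=\sH_p(x,\dots,x)$ and $\sH=\sum_p\sH_p$. On $\Omega$ the coordinates range over a compact product space. This gives the following \emph{compactness principle}: if every finite subfamily of a family of closed conditions on the coordinates holds on a non-negligible event, then some attained configuration satisfies all of them.

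On $\Omega$ the Gibbs density is at most $e^{CN}$, while the points within distance $\delta$ of a subspace of fixed dimension have uniform measure at most $\delta^{N+o(N)}$. So there is $c_0>0$ such that each point of an attained configuration is at distance at least $c_0$ from the span of the others. If the model is even, replacing a point by its negative preserves attainment.

Under $\nu$, the conditional law $\Prob_X$ of the disorder given $(\sigma^1,\dots,\sigma^n)=X=(x^1,\dots,x^n)$ has density proportional to
\[
\exp\Big(\sum_{a\le n}H(x^a)-n\log Z\Big)
\]
with respect to the standard Gaussian law. This density is log-concave, because $H$ is linear in $g$ and $\log Z$ is convex in $g$. Hence, for any $\ell$-Lipschitz function $\Phi$ of $g$,
\begin{equation}\label{eq:conc}
\Prob_X\big(|\Phi-\E_X\Phi|>s\big)\le2e^{-s^2/2\ell^2}
\end{equation}
by the Bakry--\'Emery criterion \cite{BE}. If $\Phi$ is also convex, Harg\'e's inequality \cite{Harge} states that
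\begin{equation}\label{eq:harge}
\E_X\Phi(g-\E_Xg)\le\E\Phi(g).
\end{equation}
These results are finite dimensional. For infinite mixtures, we apply them to truncations of the mixture and pass to the limit at fixed $N$.

\begin{defn}
A \emph{spine} of a point $x$ in a configuration is a family of points $x_{t,j}$, indexed by $t\in S$ and $j\ge1$, with $x\cdot x_{t,j}=t$ and $x_{t,j}\cdot x_{t',j'}=\min(t,t')$ for $(t,j)\neq(t',j')$. The \emph{ancestor} $m_t$ of $x$ is the weak limit of $x_{t,j}$ as $j\to\infty$. We set $m_1=x$.
\end{defn}

Thus $m_t\cdot m_{t'}=\min(t,t')$. The vectors $x_{t,j}-m_t$ are orthogonal to each other and to all the ancestors, including $x$.

\begin{lm}\label{lm:spine}
Let $Q$ be an ultrametric $(k+1)\times(k+1)$ matrix with off-diagonal entries in $S$. Let $B_\eta(\sigma)$ be the set of $y\in\SN^k$ such that the Gram matrix of $(\sigma,y)$ is within $\eta$ of $Q$. For all $\eta,\eps>0$ there is $c>0$ such that, for large $N$,
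\begin{equation}\label{eq:ext}
\nu\big(G^{\otimes k}(B_\eta(\sigma^1))<e^{-\eps N}\big)\le e^{-cN}.
\end{equation}
Consequently, an attained configuration can be enlarged to one in which any given point has a spine.
\end{lm}

\begin{proof}
The function $\Theta(x)=N^{-1}\log G^{\otimes k}(B_\eta(x))$ is nonpositive and $O(N^{-1/2})$-Lipschitz in $g$. By rotation invariance, $\E_x\Theta(x)$ does not depend on $x$. Proposition \ref{prop:tree} says that the $\nu$-expectation of $e^{N\Theta(\sigma^1)}$ is $e^{-o(N)}$. By \eqref{eq:conc} this forces $\E_x\Theta(x)\to0$, and a second use of \eqref{eq:conc} gives \eqref{eq:ext}.

Since $\eps$ is arbitrary, a non-negligible event involving finitely many replicas stays non-negligible if we also require $k$ new replicas to lie in $B_\eta(\sigma^1)$. The compactness principle gives the last assertion.
\end{proof}

\subsection{Comparison with a single spherical model}

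Let $x$ have a spine in an attained configuration, and let $V$ be the span of finitely many of its ancestors. Let $y$ be a point of the configuration, with $y\ne x$ if $m_1$ is one of the chosen ancestors. Write $y=w+v$ with $w\in V$ and $v\perp V$, and put $z=|w|^2$. Then $z\le1-c_0^2$.

Choose $e\in V$, finitely many $e_i\in V$ with $|e_i|<1$, a degree $p$, and real numbers $\gamma_i,\lambda,c$. For $u\perp V$ consider the expressions
\begin{gather*}
K(u)=\sum_i\gamma_i\,\partial_uH(e_i)+\lambda\big(H_p(e+cu)-H_p(e)\big),\\
Y(u)=H(w+u)-H(w)+K(u).
\end{gather*}
If vectors with these inner products are fixed in $\mathbb{R}^N$, then $Y$ has covariance $N\kappa(u\cdot u')$, for a power series $\kappa$ determined by the inner products. Let $\sK$ be the expression $K$ with $\sH$ and $\sH_p$ in place of $H$ and $H_p$.

\begin{prop}\label{prop:comp}
For every $q\in[z,1)$, we have $\cP+\sK(v)\le\sH(w)+\cB(\kappa,z,q)$.
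\end{prop}

\begin{proof}
We first prove the inequality when $V$ is instead spanned by points $x^1,\dots,x^n$ of the configuration, all different from $y$. Write $w,e,e_i$ as linear combinations of these points. If $X\in\SN^n$ has nearly the same Gram matrix as $(x^a)$, the same combinations of $X$ define a vector $w_X$ and a process $Y_X$ on
\[
\Sigma_X=\{u\perp X:|u|^2=1-|w_X|^2\}.
\]
The function $\Phi_X=N^{-1}\log\int_{\Sigma_X}e^{Y_X(u)}\td u$ is convex and $O(N^{-1/2})$-Lipschitz in $g$.

For $u\in\Sigma_X$, the covariance $C(\sigma)=\E Y_X(u)H(\sigma)$ is $O(N|u\cdot\sigma|)$, and in particular it vanishes at the points of $X$. Gaussian integration by parts therefore gives
\[
\E_XY_X(u)=-n\,\E_X\int C(\sigma)\,G(\mathrm{d}\sigma).
\]
The measure $\E_XG$ is invariant under the rotations that fix $X$. So the right side is $O(\sqrt N)$, uniformly in $u$ and $X$, and \eqref{eq:harge} yields $\E_X\Phi_X\le\E\Phi_X+o(1)$. By Gaussian interpolation, $\E\Phi_X$ is continuous in the covariance, uniformly in $N$. Fix $\eps>0$. By \eqref{eq:PB} and \eqref{eq:conc},
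\begin{equation}\label{eq:slice}
\Phi_X+\tfrac12\log(1-z)\le\cB(\kappa,z,q)+\eps
\end{equation}
outside an event of exponentially small $\Prob_X$-probability, uniformly over all $X$ whose Gram matrix is close enough to that of $(x^a)$.

Now let $X=(\sigma^1,\dots,\sigma^n)$ and $\sigma=\sigma^{n+1}$. Let $A$ be the event that sufficiently many coordinates of $(X,\sigma)$ are sufficiently close to those of $(x^1,\dots,x^n,y)$. Let $u\in\Sigma_X$ be the rescaled component of $\sigma$ orthogonal to $X$. On $A\cap\Omega$,
\[
H(\sigma)\le Y_X(u)+N\big(\sH(w)-\sK(v)+\eps\big).
\]
When $\sigma$ is uniform on $\SN$, the vector $u$ is uniform on $\Sigma_X$ and independent of the overlaps of $\sigma$ with $X$. These overlaps lie in the range allowed by $A$ with probability at most $(1-z)^{N/2}e^{\eps N}$. Moreover, $Z\ge e^{N(\cP-\eps)}$ outside a negligible event. Together with \eqref{eq:slice}, this bounds $\nu(A)$ by a negligible term plus
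\[
\exp N\big(\sH(w)-\sK(v)+\cB(\kappa,z,q)-\cP+4\eps\big).
\]
Since $A$ is not negligible, the inequality follows.

Finally, let $V$ be spanned by ancestors. Let $V_J$ be the closed span of the points $x_{t,j}$ with $j\ge J$ at the chosen levels $t$, together with $x$ if $m_1$ is chosen. Then $V_J$ is the orthogonal sum of $V$ and the closed span of the corresponding vectors $x_{t,j}-m_t$. So the projections onto $V_J$ converge strongly to the projection onto $V$. We can therefore find spans of finitely many points other than $y$ on which the projections of $y,e,e_i$ converge to $w,e,e_i$. Apply the first part to these projections, with $q$ replaced by the maximum of $q$ and the new value of $z$, and pass to the limit.
\end{proof}

\subsection{Computation of the Hamiltonian along a spine}

\begin{lm}\label{lm:values}
Let $x$ have a spine in an attained configuration, and let $t\in S$.
\begin{enumerate}
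\item[(a)] We have $\sH(m_t)=\cE(t)$ and $\sH_p(m_t)=\xi_p'(0)\psi(0)+\int_0^t\xi_p''\psi$. Moreover, $\partial_u\sH(m_t)=0$ for all $u\perp m_t$.
\item[(b)] Let $t'\in S\cup\{1\}$ with $t'>t$, and let $e$ be a linear combination of ancestors at levels at most $t$. For every real $c$,
\[
\sH_p\big(e+c(m_{t'}-m_t)\big)-\sH_p(e)=c^2\int_t^{t'}\psi(\tau)\,\xi_p''\big(e\cdot m_t+c(\tau-t)\big)\td\tau.
\]
\end{enumerate}
\end{lm}

\begin{proof}
(a) If $t=0$, then $h=0$ and $m_0=0$, and there is nothing to prove. Otherwise apply Proposition \ref{prop:comp} with $V=\mathbb{R}m_t$, $y=x_{t,j}$, $q=t$ and $K(u)=-\partial_uH(m_t)$. Here $\kappa'(0)=0$, so \eqref{eq:B} gives $\cB=\cP-\cE(t)$. Since $x_{t,j}-m_t\to0$ weakly, we obtain $\sH(m_t)\ge\cE(t)$.

Next apply \eqref{eq:GB} and Gaussian concentration to $H+\lambda H_p$, whose mixture is $\xi+(2\lambda+\lambda^2)\xi_p$. For every $m$ in the Hilbert space with $|m|^2=t$, this gives
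\[
\sH(m)+\lambda\sH_p(m)\le\cE(t)+\Big(\lambda+\frac{\lambda^2}2\Big)\Big(\xi_p'(0)\psi(0)+\int_0^t\xi_p''\psi\Big).
\]
Taking $\lambda=0$ shows that $m_t$ maximizes $\sH$ on its sphere, with value $\cE(t)$. Letting $\lambda\to0$ from both sides gives the value of $\sH_p(m_t)$.

(b) First let $t'=1$. Apply Proposition \ref{prop:comp} with $V$ spanned by $m_t$ and the ancestors occurring in $e$, with $y=x$, $q=t$ and
\[
K(u)=-\partial_uH(m_t)+\lambda\big(H_p(e+cu)-H_p(e)\big).
\]
With $\rho=e\cdot m_t$, we have
\[
\kappa(\tau)=\xi(t+\tau)-\xi(t)-\xi'(t)\tau+2\lambda\big(\xi_p(\rho+c\tau)-\xi_p(\rho)-c\tau\xi_p'(\rho)\big)+\lambda^2\kappa_2(\tau)
\]
for a polynomial $\kappa_2$. By (a), the inequality of the proposition is an equality at $\lambda=0$. So the coefficients of $\lambda$ on its two sides agree, which is the claim. For $t'<1$, subtract the formula for $(t',1)$ with base point $e+c(m_{t'}-m_t)$ from the formula for $(t,1)$ with base point $e$.
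\end{proof}

\section{Reduction to Ultrametric Configurations}\label{sec:ultra}

\begin{prop}\label{prop:profile}
Let $x$ have a spine in an attained configuration, and let $y\ne x$ be another point. There are $r\in S$ and a sign $\epsilon$, with $\epsilon=1$ unless the model is even, such that
\begin{equation}\label{eq:profile}
y\cdot m_t=\epsilon\min(t,r)\qquad\text{for all }t\in S\cup\{1\}.
\end{equation}
\end{prop}

Write $\rho(t)=y\cdot m_t$. The endpoints of the components of $S$ cut $[q_0,1]$ into finitely many blocks. Each block is either contained in $S$ or is a \emph{gap}, whose interior is disjoint from $S$. We prove \eqref{eq:profile} first at $t=q_0$ and then block by block.

\subsection{The lowest level}

If $h=0$, then $m_{q_0}=0$. Suppose $h>0$, and put $m=m_{q_0}$ and $L=\psi(0)=\psi(q_0)$. Give $y$ a spine, let $m'$ be its ancestor at level $q_0$, and write $m\cdot m'=cq_0$, so that $|c|\le1$. By Lemmas \ref{lm:S} and \ref{lm:values}(a),
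\[
\xi'(q_0)=q_0/L^2,\qquad\cE(q_0)=q_0/L,\qquad\sH(cm)=cL\xi'(cq_0).
\]
Apply Proposition \ref{prop:comp} to the points $y_{q_0,j}$, with $V=\mathbb{R}m$, $K(u)=-\gamma\partial_uH(m)$ and $q=z\vee q_0$, and let $j\to\infty$. By \eqref{eq:B},
\[
0\le cL\xi'(cq_0)-\frac{q_0}L+\frac L2\big((1+\gamma^2)\xi'(q_0)-2\gamma\xi'(cq_0)\big)+\frac{q_0(1-c^2)}{2L}.
\]
For $\gamma=\xi'(cq_0)/\xi'(q_0)$ the right side equals $-q_0(c-\gamma)^2/2L$. Hence $\xi'(cq_0)=cq_0/L^2$, and Lemma \ref{lm:S}(ii) gives $c=1$. Thus $m'=m$ and $\rho(q_0)=q_0$.

\subsection{The inequality for one block}

Let $[t_-,t_+]$ be a block, and suppose that \eqref{eq:profile} holds for $t\le t_-$ with some $r\in S$, $r\le t_-$. If $\epsilon=-1$, the model is even and we replace $y$ by $-y$. So we may assume $\epsilon=1$.

Take levels $t_-=t_0<\dots<t_k=t_+$ in $S\cup\{1\}$. Let $\Delta_j$ denote increments from $t_{j-1}$ to $t_j$, and let $\bar\rho$ be the linear interpolation of $\rho$ between these levels. The projection of $y$ on the span $V$ of $m_r,m_{t_0},\dots,m_{t_k}$ is
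\[
w=m_r+\sum_j\frac{\Delta_j\rho}{\Delta_jt}(m_{t_j}-m_{t_{j-1}}),\qquad z=|w|^2=r+\int_{t_-}^{t_+}\bar\rho'^{\,2}.
\]
Applying Lemma \ref{lm:values}(b) to one increment at a time gives
\[
\sH(w)=\cE(r)+\int_{t_-}^{t_+}\psi\,\bar\rho'^{\,2}\xi''(\bar\rho).
\]
Take
\[
K(u)=-\partial_uH(m_r)-\sum_j\gamma_j\big(\partial_uH(m_{t_j})-\partial_uH(m_{t_{j-1}})\big),
\]
with $\gamma_j=0$ if $t_j=1$. Then $\sK(v)=0$ by Lemma \ref{lm:values}(a). For $u,u'$ orthogonal to $e$ and $e'$, the covariance of $\partial_uH(e)$ and $\partial_{u'}H(e')$ is $N\xi'(e\cdot e')\,u\cdot u'$. Hence $\kappa''=\xi''(z+\cdot)$ and
\[
\kappa'(0)=\xi'(z)-\xi'(r)+\sum_j\big(\gamma_j^2\Delta_j\xi'(t)-2\gamma_j\Delta_j\xi'(\rho)\big).
\]
For $q\in[z,1)$ put $L=\psi(q)$ and $D=\psi-L$. Since $r\ge\min\supp\zeta$, we have $D>0$ on $[r,q)$. Proposition \ref{prop:comp} and \eqref{eq:B} give
\begin{multline}\label{eq:block}
0\le2\int_{t_-}^{t_+}\psi\,\bar\rho'^{\,2}\xi''(\bar\rho)+L\sum_j\big(\gamma_j^2\Delta_j\xi'(t)-2\gamma_j\Delta_j\xi'(\rho)\big)\\
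+\frac{q-z}L-\int_r^q\Big(D\xi''+\frac1\psi\Big).
\end{multline}

We will also use the following consequence of the Cauchy--Schwarz inequality. If $s\in[r,1]$, $t\in[t_-,1]$ and $(\rho-r)^2\le(s-r)(t-t_-)$, then
\begin{equation}\label{eq:cs}
|\rho|\le\sqrt{s(t-t_-+r)}\le\sqrt{st},\qquad|\xi''(\rho)|\le\xi''(\sqrt{st})\le\sqrt{\xi''(s)\xi''(t)}.
\end{equation}
Suppose that $S\neq\{q_0\}$, $s>0$ and $|\xi''(\rho)|=\sqrt{\xi''(s)\xi''(t)}$. Then Lemma \ref{lm:S}(iii) forces $|\rho|=\sqrt{st}$ and $r=t_-$. If $\xi''$ is not a monomial, we also get $s=t$.

\subsection{Blocks contained in $S$}

Here $m_t$ has orthogonal increments with $|m_t-m_{t'}|^2=|t-t'|$. By Bessel's inequality, $\rho$ is absolutely continuous with $\rho'\in L^2$. Put
\[
z(t)=r+\int_{t_-}^t\rho'^2,\qquad A(t)=\psi(t)\xi''(\rho(t)).
\]
In \eqref{eq:block} take dyadic partitions, $q=z$ and $\gamma_j=\Delta_j\xi'(\rho)/\Delta_j\xi'(t)$. As the mesh tends to zero, $\bar\rho'\to\rho'$ in $L^2$, and $z\to z(t_+)\le1-c_0^2$. Using $\xi''(t)\psi(t)^2=1$, we obtain, with $L=\psi(z(t_+))$,
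\begin{align*}
0&\le\int_{t_-}^{t_+}\Big(2A-LA^2-D(z)\xi''(z)-\frac1{\psi(z)}\Big)\td z(t)\\
&=-\int_{t_-}^{t_+}\Big(D(z)\big(\xi''(z)-A^2\big)+\frac{(\psi(z)A-1)^2}{\psi(z)}\Big)\td z(t).
\end{align*}
By \eqref{eq:cs}, $A(t)^2\le\xi''(z(t))$. So both terms in the last integrand vanish $\mathrm{d}z$-almost everywhere. Since $D(z)>0$ for $\mathrm{d}z$-almost every $t$, we conclude that
\begin{equation}\label{eq:equal}
\xi''(\rho(t))=\sqrt{\xi''(z(t))\,\xi''(t)}\qquad\text{on the support of }\mathrm{d}z.
\end{equation}

If $\mathrm{d}z=0$, then $\rho$ is constant on the block and we are done. Otherwise let $b$ be the largest point of the support of $\mathrm{d}z$. The equality case of \eqref{eq:cs} gives $r=t_-$ and $|\rho(b)|=z(b)=b$. Hence $\rho'$ is a constant sign on $[r,b]$, and $\rho'=0$ on $[b,t_+]$. The sign can be negative only if $r=0$. In that case $h=0$, and \eqref{eq:equal} shows that $\xi''$ is even, so the model is even. This proves \eqref{eq:profile} up to $t_+$, with $b$ in place of $r$.

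\subsection{Gaps}

Let $[t_-,t_+]$ be a gap. Put $\delta=t_+-t_-$, $\psi_\pm=\psi(t_\pm)$ and $a=\alpha(t_-)>0$. On the gap, $\psi$ is linear with slope $-a$. If $t_+<1$, then $F(t_\pm)=0$ gives
\begin{equation}\label{eq:gap}
\xi'(t_+)-\xi'(t_-)=\frac\delta{\psi_-\psi_+}.
\end{equation}
Let $\Delta=\rho(t_+)-r$. If $\Delta=0$ we are done, so suppose that $\Delta\ne0$ and let $\epsilon'$ be its sign. We use \eqref{eq:block} with $k=1$. Since $z=r+\Delta^2/\delta<1$, we have $\Delta^2<\delta(1-r)$.

To choose $q$ and $\gamma_1$, we construct a curve that matches the levels $s$ of $y$ with levels $t(s)$ in the gap. Given $q\in(r,1)$ and $U_0\ge0$, define on $[r,q]$
\begin{gather*}
U(s)=U_0+a\int_s^q\Big(1-\frac{L^2}{\psi^2}\Big),\qquad P(s)=\psi_-\exp\Big(-a\int_r^s\frac{D^2}{\psi^2U}\Big),\qquad\Lambda=\sqrt{PU},\\
t(s)=t_-+\frac{\psi_--P(s)}a,\qquad\varrho(s)=\frac{\Lambda(r)-\Lambda(s)}a.
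\end{gather*}
By concavity of $D$, we have $U(s)\ge a(q-s)D(s)/2\psi(s)$. Also $D(s)\le q-s$. So $aD^2/\psi^2U\le2/L$, even when $U_0=0$. Differentiating gives
\begin{equation}\label{eq:curve}
t'=\frac{PD^2}{\psi^2U},\qquad\Lambda\varrho'=\frac{PD}\psi,\qquad\varrho'^2=t'.
\end{equation}

\begin{lm}\label{lm:curve}
There are $q$ and $U_0$ such that $\varrho(q)=|\Delta|$ and $t(q)\le t_+$, with $t(q)=t_+$ if $U_0>0$.
\end{lm}

\begin{proof}
By dominated convergence, $P(q)$ is continuous in $(q,U_0)$. It increases strictly to $\psi_-$ as $U_0\to\infty$. Let $U_0(q)$ be the least $U_0\ge0$ with $P(q)\ge\psi_+$, which is the condition $t(q)\le t_+$. Then $U_0(q)$, and hence $\varrho(q)$, are continuous in $q$. By \eqref{eq:curve}, $\varrho(q)^2\le\delta(q-r)$, which tends to zero as $q\downarrow r$.

As $q\uparrow1$, we have $L\to0$ and $U(r)-U_0\to a(1-r)$. If $t_+=1$, then $U_0(q)=0$. If $t_+<1$, then for fixed $U_0>0$ the ratio $\psi_-/P(q)$ tends to $1+a(1-r)/U_0$, so $U_0(q)\to(1-r)\psi_+/\delta$. In both cases $\varrho(q)\to\sqrt{\delta(1-r)}>|\Delta|$. The intermediate value theorem completes the proof.
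\end{proof}

Fix these parameters. Then $\psi(t(s))=P(s)$. Also $\varrho(s)^2\le(s-r)(t(s)-t_-)$, so $q\ge z$ and \eqref{eq:cs} applies to $\tilde\rho(s)=r+\epsilon'\varrho(s)$. Put $c=\Delta/\delta$ and choose
\[
L\gamma_1=c\psi_+-\epsilon'\Lambda(q),
\]
which is zero if $t_+=1$. On the gap, $c\psi(t)=c\psi_++a(r+\Delta-\bar\rho(t))$. Changing variables to $\bar\rho$ and then to $s$, we find
\[
2\int_{t_-}^{t_+}\psi c^2\xi''(\bar\rho)-2L\gamma_1\Delta_1\xi'(\rho)=2\int_r^q\Lambda\varrho'\,\xi''(\tilde\rho)\td s.
\]
Next, \eqref{eq:gap} and $\Lambda(r)=\Lambda(q)+a|\Delta|$ give
\[
L\gamma_1^2\Delta_1\xi'(t)-\frac{c^2\delta}L=\frac1{aL}\Big(\frac{\Lambda(q)^2}{\psi_+}-\frac{\Lambda(r)^2}{\psi_-}\Big)=\frac{U(q)-U(r)}{aL}=-\frac1L\int_r^q\Big(1-\frac{L^2}{\psi^2}\Big),
\]
where $\Lambda(q)^2/\psi_+$ is read as zero if $t_+=1$. Substituting in \eqref{eq:block}, with $q-z=q-r-c^2\delta$, yields
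\begin{equation}\label{eq:gap2}
0\le\int_r^q\Big(2\Lambda\varrho'\,\xi''(\tilde\rho)-D\xi''(s)-\frac D{\psi^2}\Big)\td s.
\end{equation}

Define $\omega$ on the gap by $\omega(t(s))=\Lambda(s)^2/D(s)$ for $s<q$, and $\omega=0$ on $[t(q),t_+]$. By \eqref{eq:curve},
\[
\omega t'=\frac{P^2D}{\psi^2},\qquad(\Lambda\varrho')^2=D\,\omega t'.
\]
The first identity gives $\int_r^qD/\psi^2=\int_{t_-}^{t_+}\omega/\psi^2$. Since $F'=\xi''-\psi^{-2}$, we can rewrite \eqref{eq:gap2} as
\begin{equation}\label{eq:gap3}
\int_r^q\Big(D\,\xi''(s)+\omega t'\,\xi''(t(s))-2\Lambda\varrho'\,\xi''(\tilde\rho)\Big)\td s\le\int_{t_-}^{t_+}\omega F'.
\end{equation}
By the second identity, \eqref{eq:cs} and the inequality of arithmetic and geometric means, the integrand on the left is nonnegative.

\begin{lm}\label{lm:convex}
We have $\int_{t_-}^{t_+}\omega F'\le0$. If equality holds, then $t(q)=t_+<1$ and $P/\psi$ is constant on $[r,q]$.
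\end{lm}

\begin{proof}
Let $\theta=U\psi/D^2$, and evaluate $\alpha$, $\psi$ and $D$ at $s$. From \eqref{eq:curve}, almost everywhere,
\[
\omega'(t(s))=\alpha\theta^2-2a\theta,\qquad\theta'=(\alpha\theta-a)\frac{\psi+L}{\psi D}.
\]
Therefore
\begin{equation}\label{eq:convex}
\mathrm{d}\big(\alpha\theta^2-2a\theta\big)=\theta^2\td\alpha+2(\alpha\theta-a)^2\,\frac{\psi+L}{\psi D}\td s\ge0,
\end{equation}
so $\omega$ is convex on $[t_-,t(q))$. If $t(q)<t_+$, then $U_0=0$, so $U(s)=O((q-s)D(s))$ and $\omega(t)\to0$ as $t\uparrow t(q)$. In all cases $\omega$ is thus convex and integrable on $[t_-,t_+)$.

The function $\bar f=\max f-f$ is positive in the interior of the gap and vanishes to second order at each endpoint that lies in $S$. Integrating by parts twice,
\[
\int_{t_-}^{t_+}\omega F'=-\int_{(t_-,t_+)}\bar f\td\omega'\le0.
\]
There is no boundary term at $t_+$. Indeed, if $t_+=1$, then $P(q)>0$ gives $t(q)<1$, and $\omega$ vanishes near $1$. If $t_+<1$, convexity and integrability give $(t_+-t)\omega(t)\to0$ and $(t_+-t)^2\omega'(t)\to0$.

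Equality forces $\omega$ to be affine in the interior of the gap. Then $t(q)=t_+<1$, and $\alpha\theta=a$ almost everywhere by \eqref{eq:convex}. Hence $P'/P=-a/\psi\theta=-\alpha/\psi=\psi'/\psi$.
\end{proof}

Both sides of \eqref{eq:gap3} therefore vanish. So $t_+\in S$, and
\[
\xi''(\tilde\rho(s))=\sqrt{\xi''(s)\xi''(t(s))}\qquad\text{for }r<s<q.
\]
The equality case of \eqref{eq:cs} gives $r=t_-$ and $|\tilde\rho(s)|=\sqrt{s\,t(s)}$. Then $P(r)=\psi(r)$, so $P=\psi$ by Lemma \ref{lm:convex}. This means that $t(s)=s$, $\varrho(s)=s-r$ and $|\Delta|=\delta$. If $\epsilon'=-1$, then $|\tilde\rho(s)|=s$ forces $r=0$, and the last display shows that the model is even. Thus \eqref{eq:profile} holds up to $t_+$, with $t_+$ in place of $r$. This completes the proof of Proposition \ref{prop:profile}.

\subsection{Proof of Theorem \ref{thm:ultra}}\label{sec:proofultra}

Take an attained configuration with $n$ points and give each of them a spine. By Proposition \ref{prop:profile}, the overlaps of distinct points lie in $S$, up to sign in the even case.

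Suppose that $x\cdot y\ge t$ for some positive $t\in S$, and let $m_t^x$ and $m_t^y$ be the two ancestors at level $t$. Proposition \ref{prop:profile} gives $y\cdot m_t^x=t$, that is, $x_{t,j}\cdot y\to t$. Applied to the spine of $y$ and the points $x_{t,j}$, it then gives $x_{t,j}\cdot m_t^y\to t$. Hence $m_t^x=m_t^y$. If also $x\cdot y'\ge t$, then $y'\cdot m_t^y=y'\cdot m_t^x=t$, and so $y'\cdot y\ge t$.

In the even case we apply this after changing signs. It shows that the absolute overlaps are ultrametric and that every triple product $(x\cdot y)(y\cdot y')(y'\cdot x)$ is nonnegative. In both cases the Gram matrix lies in $\cU_n$. By the compactness principle, the event $\mathrm{dist}(R^n,\cU_n)\ge\eta$ is negligible for every ultrafilter, which is the upper bound. The converse is Proposition \ref{prop:tree}, together with the sign symmetry in the even case.

It remains to restore the deterministic field. After a rotation, the model with Gaussian field is the model with deterministic field $h|g^{(1)}|$, where $g^{(1)}=(g_i)_{i\le N}$ is independent of the other couplings. For each $\eps>0$, we have $\big||g^{(1)}|-1\big|\le\eps$ with probability tending to one, and on this event the two Gibbs densities differ by a factor of at most $e^{2h\eps N}$. So the upper bound carries over, as does every exponential bound on an event defined by overlaps and by values of $H_p$ with $p\ge2$. The estimate \eqref{eq:ext} carries over for the same reason, and it implies the converse. \qed

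\section{The Gaussian Representation of the Spin Distribution}\label{sec:spin}

From now on the field is deterministic.

\subsection{The Ghirlanda--Guerra identities}

\begin{prop}\label{prop:GG}
The array $(R_{ll'})$ converges in law to $(\epsilon_l\epsilon_{l'}Q_{ll'})$.
\end{prop}

\begin{proof}
For the exceptional model, $\zeta=\delta_{q_*}$. If $q_*>0$, then $|R_{12}|\to q_*$ and $R_{12}R_{23}R_{31}\to q_*^3$ in probability by \cite[(1.14) and Example 2]{PT}. If $q_*=0$, differentiating the free energy in $\beta_2$ gives $R_{12}\to0$ (this is immediate if $\beta_2=0$). The claim follows from the sign symmetry.

Now let the model be non-exceptional. Pass to a subsequence along which the array converges, and let $Q$ be the limit of $(|R_{ll'}|)$. By Theorem \ref{thm:ultra}, $Q$ is ultrametric with off-diagonal entries in $S$, and the signed limit has the form $(\epsilon_l\epsilon_{l'}Q_{ll'})$. In the even case, the symmetry $\sigma^l\mapsto-\sigma^l$ lets us take the signs uniform and independent of $Q$. It remains to prove \eqref{eq:GG}. This is clear if $S=\{q_0\}$, so assume otherwise and fix $p\ge2$ with $\beta_p>0$.

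Fix $n\ge1$ and a continuous function $\varphi$ of $(Q_{ab})_{a,b\le n}$, which at finite $N$ we evaluate at $(|R_{ab}|)$. Define a signed measure $\mu$ on $S$, of total mass zero, by
\[
\int\chi\td\mu=\E\,\varphi\Big(\sum_{a=2}^n\chi(Q_{1a})-n\chi(Q_{1,n+1})+\int\chi\td\zeta\Big).
\]
We must show that $\mu=0$. We claim that
\begin{equation}\label{eq:tests}
\int(r-t)_+^2\,\mu(\mathrm{d}r)=0\ \text{ for all }t\in S\setminus\{0\},\qquad\int r^p\,\mu(\mathrm{d}r)=0\ \text{ if }h=0.
\end{equation}

Let $t\in S\setminus\{0\}$, and let $B_\eta(\sigma)$ be as in Lemma \ref{lm:spine}, for the matrix whose off-diagonal entries all equal $t$. Given the disorder and the replicas, sample $y=(y_1,\dots,y_k)$ and $y'$ independently from $G^{\otimes k}$ conditioned on $B_\eta(\sigma^1)$. By \eqref{eq:ext}, any event of exponentially small $\nu$-probability has vanishing probability under this sampling. Put $\bar y=k^{-1}\sum_jy_j$, $v=\sigma^1-\bar y$ and
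\[
T=N^{-1}\partial_v^2H_p(\bar y),\qquad C(\sigma)=\xi_p''(\bar y\cdot\sigma)\,(v\cdot\sigma)^2.
\]
For fixed vectors, $C(\sigma)$ is the covariance of $T$ and $H(\sigma)$. Gaussian integration by parts gives
\begin{equation}\label{eq:ibp}
\E\,\varphi T=\E\,\varphi\Big(\sum_{a\le n}C(\sigma^a)-nC(\sigma^{n+1})+\sum_{j\le k}\big(C(y_j)-C(y_j')\big)\Big).
\end{equation}
We let $N\to\infty$, then $\eta\to0$, then $k\to\infty$.

By Theorem \ref{thm:ultra}, after the first two limits the Gram matrix of all these points lies in $\cU_{n+1+2k}$. If one of them, $\sigma$, has $\sigma\cdot\sigma^1=\epsilon r$ with $r\ge0$, then $y_j\cdot\sigma=\epsilon\min(t,r)$ for all but at most one $j$. Hence
\[
C(\sigma)=\xi_p''(t)(r-t)_+^2+O(1/k),
\]
and $C(\sigma)=O(1/k^2)$ when $r=t$. In particular, the sum over $j$ in \eqref{eq:ibp} is $O(1/k)$.

For the left side, consider an attained configuration of points $x,y_1,\dots,y_k$ with all overlaps equal to $t$, and give $x$ a spine. Proposition \ref{prop:profile} gives $y_j\cdot m_t=t$, so $|\bar y-m_t|^2=(1-t)/k$. Comparing coefficients of $c^2$ in Lemma \ref{lm:values}(b), with $e=m_t$ and $t'=1$, gives
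\begin{align*}
\partial_{x-\bar y}^2\sH_p(\bar y)&=2\xi_p''(t)\int_t^1\psi+O(k^{-1/2})\\
&=\xi_p''(t)\Big((1-t)^2-\int(r-t)_+^2\,\zeta(\mathrm{d}r)\Big)+O(k^{-1/2}).
\end{align*}
By the compactness principle, for small $\eta$ the variable $T$ is within $O(k^{-1/2})$ of this value with probability tending to one. Since $T$ is bounded in $L^2$, the limit of \eqref{eq:ibp} is the first identity in \eqref{eq:tests}.

For the second identity, take $T=H_p(\sigma^1)/N$ and no auxiliary replicas. By Lemma \ref{lm:values}(b) with $t=0$, $t'=1$, $e=0$ and $c=1$, this variable concentrates at $\int_0^1\xi_p''\psi=\xi_p(1)-\int\xi_p\td\zeta$. The same integration by parts gives the claim.

Suppose now that $\mu\ne0$, and let $\tau$ be the largest point of its support. Since the total mass is zero, $\tau>q_0$. If $S$ contains an interval to the left of $\tau$, then $t\mapsto\int(r-t)_+^2\,\mu(\mathrm{d}r)$ vanishes near $\tau$. Its third distributional derivative is $-2\mu$, so this is impossible. Otherwise $\tau$ is the right endpoint of a gap $[t,\tau]$ and must be an atom of $\mu$. But the first identity in \eqref{eq:tests} if $t>0$, or the second if $t=0$, gives $\mu(\{\tau\})=0$. Hence $\mu=0$.
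\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Suppose that $h>0$, and let $\mathbf{1}=(1,\dots,1)$. Taking $\zeta$ as a trial measure in \eqref{eq:CS} shows that the free energy at field $h+\lambda$ is at most $\cP+(h\lambda+\lambda^2/2)\psi(0)$. Markov's inequality and concentration of the free energy then give $\sigma^l\cdot\mathbf{1}\to M$ in probability.

The measure $\nu$ is invariant under the rotations that fix $\mathbf{1}$, acting on all replicas at once. Condition on the overlaps and magnetizations of $\sigma^1,\dots,\sigma^k$. The components of these replicas orthogonal to $\mathbf{1}$ are then a Haar rotation of fixed vectors with Gram matrix $R_{ll'}-(\sigma^l\cdot\mathbf{1})(\sigma^{l'}\cdot\mathbf{1})$. Any fixed number of coordinates of a uniformly random orthonormal $k$-frame in $\mathbf{1}^\perp$ converge to i.i.d.\ standard Gaussians, as one sees by applying the Gram--Schmidt procedure to Gaussian vectors. So the theorem follows from Proposition \ref{prop:GG}. If $h=0$, the same argument applies with the full rotation group. \qed

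\subsection{The local field representation}\label{sec:local}

Let $h=0$ and let the model be non-exceptional. The Parisi equation in \cite{Adh} has terminal condition $x^2/2b$, where $b=1+\int_0^1\alpha(t)(t\xi'(t))'\td t$. Up to a function of $t$, its solution is $x^2/2d(t)$ with $d(t)=b-\int_t^1\alpha\xi''$. Since $F=0$ on $\supp\zeta$,
\[
d(0)=1+\int(1-t)\xi'(t)\,\zeta(\mathrm{d}t)=1-\int_0^{q_*}\Big(\frac{1-t}{\psi(t)}\Big)'\td t=\frac1{\psi(0)}.
\]
Also $(d-1/\psi)'=\alpha F'$, and the integral of $\alpha F'$ between two points of $S$ vanishes. Hence $d=1/\psi$ on $S$.

The local field of \cite{Adh} solves $\mathrm{d}\mathcal{X}_t=\alpha\xi''\mathcal{X}_t\,d(t)^{-1}\td t+\sqrt{\xi''}\td B_t$, where $B$ is Brownian motion on the tree. So $\mathcal{X}_t/d(t)$ is a Gaussian martingale. Its variance $\int_0^t\xi''/d^2$ equals $t$ for $t\in S$, by Lemma \ref{lm:S}(i) on intervals and by $d'=\alpha\xi''$ on gaps. Given the local field, the spin in \cite{Adh} is Gaussian with mean $\mathcal{X}_{q_*}/d(q_*)$ and variance $1/d(q_*)=1-q_*$. These spins therefore have covariance $Q_{ll'}$, as in Theorem \ref{thm:main}. Thus the representation of \cite{Adh} holds without genericity, up to the random signs in even models.

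\appendix
\section{Computations for the Variational Problem}\label{app}

\subsection{The set $S$}

Formula \eqref{eq:CS} and the characterization of its minimizer are stated in the literature for rapidly decaying coefficients. Truncating the mixture at degree $k$ changes both sides of \eqref{eq:CS} by at most $\sum_{p>k}\beta_p^2$, so the formula holds under Assumption \ref{ass}. Since $\psi(t)\le1-t$ and $F=0$ on $S$, the minimizers for the truncations are supported in $\{t/(1-t)\le\xi'(1)\}$. Any limit point of them satisfies $\supp\zeta\subset S$, and it is the unique minimizer by strict convexity.

We also use the ground state formula \cite{ChenSen,JTlow}. If $Y$ has covariance $N\kappa(u\cdot u')$ and $\kappa$ converges beyond $a$, then
\begin{equation}\label{eq:GS}
\lim\frac1N\E\max_{|u|^2=a}Y(u)=\min_\phi\frac12\Big(\kappa'(0)\phi(0)+\int_0^a\big(\kappa''\phi+1/\phi\big)\Big),
\end{equation}
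where $\phi$ ranges over positive, concave, nonincreasing functions on $[0,a]$. A function $\phi$ is the minimizer if $\kappa'(s)-\int_0^s\phi^{-2}$ vanishes at $s=a$, and its primitive attains its maximum over $[0,a]$ at $a$ and on the support of the measure with distribution function $-\phi'$.

\begin{proof}[Proof of Lemma \ref{lm:S}]
The function $f$ is $C^2$ on $[0,1)$ and tends to $-\infty$ at $1$, and $F(0)=h^2\ge0$. So $S$ is compact, $F=0$ on $S$, and $F'\le0$ on $S\setminus\{0\}$. On a nondegenerate interval of $S$ we have $F'=0$, that is, $\xi''\psi^2=1$.

Let $q=\min\supp\zeta$. If $q=0$, then $F(0)=0$ and $h=0$. If $q>0$, then $F(t)=\xi'(t)-t/\psi(0)^2$ on $[0,q]$. This expression is nonincreasing on $[-q,q]$, because $|\xi''|\le\xi''(q)\le\psi(0)^{-2}$ there. It is analytic, and it is not identically zero since the model is not exceptional. So it is strictly decreasing, and (ii) follows.

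If $\xi''$ is constant, then $h>0$ and $F$ is concave with $F(0)>0$, so $S$ is a point. On a nondegenerate interval of $S$, the function $(\xi'')^{-1/2}=\psi$ is concave and strictly decreasing, which excludes monomials. This proves (iii).

The finiteness in (i) is due to Jagannath and Tobasco \cite{JT}; we recall the argument. Suppose that infinitely many gaps accumulate at a point, and let $\chi=(\xi'')^{-1/2}$. The sign of $\chi''$ is that of the analytic function $3(\xi''')^2-2\xi''\xi''''$. So it is constant on an open interval $J$ containing infinitely many gaps. On each gap, $F$ vanishes at both ends but not identically, so $F'$ changes sign, and hence so does $\psi-\chi$. If $\chi''>0$ on $J$, then $\psi-\chi$ is strictly concave and has at most two zeros in $J$. If $\chi''\le0$ on $J$, then $\psi-\chi$ is convex on each gap and nonpositive at its ends. Both cases are contradictory.
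\end{proof}

\subsection{Construction of ultrametric trees}

In this subsection the field is Gaussian. For $\sum2^p\beta_p^2<\infty$, the next result follows from \cite[Theorem 1.5]{HS}. To cover Assumption \ref{ass}, we repeat the gluing argument of that paper, which rests on Subag's uniform concentration \cite{SubLand}.

\begin{prop}\label{prop:tree}
Let $Q$ be an ultrametric $n\times n$ matrix with off-diagonal entries in $S$. Then $R^n$ lies in any given neighborhood of $Q$ with $\nu$-probability $e^{-o(N)}$.
\end{prop}

\begin{proof}
Fix $t\in S$ and $t'\in S\cup\{1\}$ with $t'>t$. For $|m|^2=t$, the process
\[
H^m(u)=H(m+u)-H(m)-\partial_uH(m)\quad\text{on}\quad\Sigma=\{u\perp m:|u|^2=t'-t\}
\]
has mixture $\xi(t+s)-\xi(t)-\xi'(t)s$, which has no linear term. Let $\mathcal{F}(\beta)$ be its limiting free energy at inverse temperature $\beta$. Since $F=0$ and $f$ is maximal on $S$, the function $\psi(t+\cdot)$ satisfies the optimality conditions for \eqref{eq:GS} if $t'<1$, and for \eqref{eq:CS} after rescaling if $t'=1$. Hence
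\begin{equation}\label{eq:bandvalues}
\begin{aligned}
\lim_{\beta\to\infty}\mathcal{F}(\beta)/\beta&=\cE(t')-\cE(t)&&\text{if }t'<1,\\
\mathcal{F}(1)+\tfrac12\log(1-t)&=\cP-\cE(t)&&\text{if }t'=1.
\end{aligned}
\end{equation}
In the same way, $N^{-1}\max_{|m|^2=q_0}H(m)\to\cE(q_0)$.

Fix $\beta,\eta>0$ and $d\ge1$. We claim that with probability tending to one, for all $m$ with $|m|^2=t$ and all subspaces $V$ of dimension at most $d$,
\begin{equation}\label{eq:uniform}
\frac1N\log\int_\Sigma\mathbf{1}\{|\Pi_Vu|\le\eta\}\,e^{\beta(H(m+u)-H(m))}\td u\ge\mathcal{F}(\beta)-\eta,
\end{equation}
where $\Pi_V$ is the projection on $V$. To see this, let
\[
\Gamma(m)=\frac1{kN}\log\int_{\Sigma^k}\mathbf{1}\{|u_i\cdot u_j|\le1/k\text{ for }i\ne j\}\,e^{\beta\sum_jH^m(u_j)}\td u_1\cdots\mathrm{d}u_k.
\]
For a mixture without a linear term, constraining finitely many replicas to be nearly orthogonal does not change their limiting free energy; see \cite{SubLand} or \cite[Theorem 1.5]{HS}. This extends to our mixture by truncation, so $\E\Gamma(m)\to\mathcal{F}(\beta)$.

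The exponent in $\Gamma$ has variance $O(kN)$. So a deviation of $\Gamma(m)$ by $\eta/4$ has probability at most $2e^{-ck\eta^2N}$, with $c$ independent of $k$. On $\Omega$, the function $\Gamma$ has a modulus of continuity independent of $k$ and $N$. For large $k$, a union bound over a net therefore gives $\Gamma\ge\mathcal{F}(\beta)-\eta/2$ everywhere, with probability tending to one.

The Gram matrix of the $u_j$ has norm at most $2$. Hence $\sum_j\partial_{u_j}H(m)=O(\sqrt kN)$ on $\Omega$, and at most $2d/\eta^2$ of the $u_j$ have $|\Pi_Vu_j|>\eta$. Sum over the possible sets of such indices, bound each of their factors by $e^{CN}$, and drop the orthogonality constraint. For large $k$ this gives \eqref{eq:uniform}.

The matrix $Q$ describes a finite tree, with a root at level $q_0$, branch points at levels in $S$, and $n$ leaves at level $1$. Place the root at a maximizer of $H$ on $\{|m|^2=q_0\}$. Place the branch points one at a time, each after its parent, using \eqref{eq:uniform} with $\beta$ large and $V$ the span of the points already placed. By \eqref{eq:bandvalues}, a point at level $t$ can be given energy at least $N(\cE(t)-o(1))$, where $o(1)\to0$ as $\eta\to0$ and $\beta\to\infty$.

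Finally, choose the leaves one at a time in the same way, with $\beta=1$. By \eqref{eq:uniform}, \eqref{eq:bandvalues} and the uniform continuity of $H/N$, a small neighborhood of the admissible positions for each leaf has Gibbs measure at least $e^{-o(1)N}$, whatever the earlier choices. The increments along the tree are nearly orthogonal, so the Gram matrix of the leaves is within $o(1)$ of $Q$.
\end{proof}

\end{document}
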